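\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Ncal}{\mathcal N}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Automorphisms with equal dynamical degrees]{Salem numbers and Kummer rigidity for threefold automorphisms with equal dynamical degrees}
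\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bogomolov inequality, multipolarization, dynamical degree, Salem number, Calabi-Yau threefold}

\begin{abstract}
We apply the Bogomolov inequality and the Hermitian-Einstein equation for multipolarizations to automorphisms of projective threefolds with $d_1=d_2>1$. Such an automorphism has a canonical invariant ray of curve classes $\R_{>0}\zeta$. If the ray is irrational, the automorphism comes from an abelian threefold. If $d_1$ is a Salem number and $K_X\cdot\zeta\le0$, it preserves a fibration. In particular, an automorphism of positive entropy of a Calabi-Yau threefold preserves a fibration if and only if $d_1$ is a Salem number. One case of the second result uses a recent theorem on numerical semiampleness.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be an automorphism of a smooth complex projective threefold $X$. Its \emph{dynamical degrees} $d_1$ and $d_2$ are the spectral radii of $f^*$ on divisor classes and on curve classes. The entropy is positive exactly when $d_1>1$. One calls $f$ \emph{imprimitive} if it preserves a rational fibration over a curve or a surface. One calls it \emph{Kummer} if it is birationally conjugate to the map induced on $\mathsf A/\Gamma$ by an automorphism of an abelian threefold $\mathsf A$ that normalizes a finite group $\Gamma$. An imprimitive automorphism has $d_1=d_2$ (cf.\ \cite{DN}).

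Our subject is the case $d_1=d_2=\lambda>1$. Guedj \cite{Gu} conjectured that a map without a dominant dynamical degree preserves a fibration. Oguiso and Truong \cite{OT} found an arithmetic obstruction: if $f$ is imprimitive, then $\lambda$ is a \emph{Salem number}. By this we mean that its other conjugates are $\lambda^{-1}$ and possibly some numbers of modulus one. They also studied the converse on complex tori, where they found counterexamples to the conjecture. For pseudo-automorphisms, see \cite{BCK}.

Two questions remain. Is the Salem condition sufficient for a fibration? Do the exceptions to Guedj's conjecture all come from tori? The closest results we know beyond tori are Lo Bianco's description of the spectrum of $f^*$ \cite{LB} and a theorem of Lesieutre \cite{Le}. The latter says that, after iteration, either $K_X\equiv0$, or $f$ is imprimitive, or $f$ descends along a divisorial contraction. It gives no information on Calabi-Yau threefolds, which are one of the basic cases of the classification problem \cite{Og}.

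There are nef classes $L_\pm$, unique up to scale, with $f^*L_\pm=\lambda^{\pm1}L_\pm$. They form a multipolarization, and their product
$$
\zeta=L_+\cdot L_-
$$
is a nonzero invariant curve class, which we call the \emph{neutral class}. We say that $\zeta$ is \emph{rational} if some positive multiple of it is a rational class. We prove
\begin{enumerate}
\item if $\zeta$ is not rational, then $f$ is Kummer (Theorem \ref{thm:kummer});
\item if $\lambda$ is a Salem number, then $\zeta$ is rational, and if also $K_X\cdot\zeta\le0$, then $f$ is imprimitive (Theorem \ref{thm:salem});
\item if $K_X\equiv0$, an automorphism of positive entropy is imprimitive if and only if $d_1$ is a Salem number, and it then preserves an elliptic fibration (Corollary \ref{cor:cy}).
\end{enumerate}
Item (3) settles the first question for Calabi-Yau threefolds. We do not obtain a classification of all pairs $(X,f)$. Two cases are left open: $\lambda$ Salem with $K_X\cdot\zeta>0$, and $\zeta$ rational with $\lambda$ not Salem. Item (3), and one case of item (2), use the preprint \cite{OAI}. Item (1) is independent of it.

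The method comes from Chen and Wentworth \cite{CW}. They observed that a product $\omega_0\wedge\theta$ of different K\"ahler forms defines a balanced metric, for which the Donaldson-Uhlenbeck-Yau theorem holds, and that the Hodge-Riemann relations for $\theta$ then give a Bogomolov inequality. So the class that measures the discriminant $\Delta$ is only one factor of the class that defines stability. We use this freedom as follows. Put $D=L_++L_-$. For suitable classes $\nu$ with $\nu\cdot D=0$, we show that $D+\nu$ and $D-\nu$ are both nef. This gives different factorizations of one polarization:
$$
2\zeta=(D+\nu)\cdot D=(D-\nu)\cdot D.
$$
For an invariant $\zeta$-semistable Higgs sheaf we have $\Delta\cdot D=0$, so the two Bogomolov inequalities force $\Delta\cdot\nu=0$. Since $\Delta$ is a rational class, irrationality of $\zeta$ spreads this vanishing to a nef and big class, and we reach the case of equality. When $\lambda$ is a Salem number, the classes $D+\nu$ instead include rational ones, and these produce the fibration.

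Several other ideas are borrowed. The use of Hodge-Riemann relations for nef eigenclasses goes back to Dinh and Sibony \cite{DS}. Detecting torus quotients by the invariance of Chern classes is the strategy of \cite{CZ,Zh}. The proof of nefness is modeled on \cite{dFKL,Ku}. The Higgs sheaf in Proposition \ref{prop:chern} is Simpson's \cite{Si}, and the determinant argument in Section \ref{sec:fib} follows \cite{DPS,LOP}.

\section{Bogomolov inequality for nef multipolarizations}

Fix a divisor $H$ which is twice a very ample one. Let $N$ and $N_1$ be the dual spaces of real divisor and curve classes, and regard the product of two divisor classes as an element of $N_1$. For a nef class $A$, put $q_A(a,b)=a\cdot b\cdot A$ and $q_A(a)=q_A(a,a)$. By the Hodge-Riemann relations, $q_A$ has at most one positive eigenvalue, and it is nondegenerate if $A$ is ample. Thus, when $q_A(\eta)>0$:
\begin{itemize}
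\item[(H1)] a class $a$ with $q_A(a,\eta)=0$ and $q_A(a)\ge0$ lies in the radical;
\item[(H2)] if $a,b$ have nonnegative square and pair positively with $\eta$, then $q_A(a,b)\ge0$. Equality forces both to be isotropic and $a-cb$ to lie in the radical for some $c>0$.
\end{itemize}

If $A,\eta$ are nef and $A\eta\ne0$, then $A\eta$ is a movable class. It defines slopes and Harder-Narasimhan filtrations \cite{GKP}. For a torsion-free sheaf $E$ of rank $r$, write
$$
\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2=c_1(E)^2-2r\ch_2(E).
$$
Embedding $E$ in a sum of line bundles, we find a constant $C$ such that
\begin{equation}\label{eqn:bound}
CH-c_1(F)\ \text{ is pseudoeffective for every subsheaf } F\subset E.
\end{equation}

\begin{thm}[{\cite[\S\S2--3]{CW}}]\label{thm:cw}
Let $\omega_0,\theta$ be K\"ahler forms on $X$, and let $E$ be a Higgs bundle that is stable with respect to $[\omega_0][\theta]$. Then $E$ has a metric whose associated connection satisfies
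$$
\sqrt{-1}F\wedge\omega_0\wedge\theta=\kappa\cdot\Id\cdot\,\omega_0^2\wedge\theta
$$
for a constant $\kappa$, and $\Delta(E)\cdot[\theta]\ge0$. When the Higgs field vanishes, the form $F'=\sqrt{-1}F-\kappa\,\omega_0\Id$ satisfies $\tr(F'\wedge F')\wedge\theta\le0$ at every point.
\end{thm}

We need a version for nef real classes. For an algebraic approach to such inequalities, see \cite{La}.

\begin{prop}\label{prop:bog}
Let $A,\eta$ be nef with $A\eta\neq0$. If $E$ is an $A\eta$-semistable torsion-free Higgs sheaf, then $\Delta(E)\cdot A\ge0$.
\end{prop}

\begin{proof}
Suppose first that $A,\eta$ are rational and ample and that $E$ is stable. Passing to the double dual does not increase $\Delta\cdot A$, so assume $E$ is reflexive. After a modification over finitely many points, the pullback of $E$ modulo torsion is a Higgs bundle. Degrees of its subsheaves are discrete, so by \eqref{eqn:bound} it stays stable for small ample perturbations of the pullbacks of $A$ and $\eta$. Apply Theorem \ref{thm:cw} and take the limit.

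In general, choose rational classes $A_\varepsilon,\eta_\varepsilon$ such that $A_\varepsilon-A$ and $\eta_\varepsilon-\eta-\varepsilon H$ are ample of size $O(\varepsilon)$. Filter $E$ by Higgs subsheaves with $A_\varepsilon\eta_\varepsilon$-stable quotients $Q_i$ of nonincreasing slopes. Let $r_i$ be their ranks, and put $z_i=c_1(Q_i)/r_i-c_1(E)/r$. By \eqref{eqn:bound} and semistability, $z_iA_\varepsilon\eta_\varepsilon=O(\varepsilon)$. Also $A_\varepsilon\eta_\varepsilon^2\ge\varepsilon A\eta H>0$. Hence
$$
\frac{\Delta(E)A_\varepsilon}{r}=\sum_i\frac{\Delta(Q_i)A_\varepsilon}{r_i}-\sum_ir_iz_i^2A_\varepsilon
\ge-\sum_ir_i\frac{(z_iA_\varepsilon\eta_\varepsilon)^2}{A_\varepsilon\eta_\varepsilon^2}=O(\varepsilon).\qedhere
$$
\end{proof}

\begin{cor}\label{cor:walls}
Let $A,\eta$ be nef with $A\eta^2>0$. Let $E$ be torsion-free, with $c_1(E)\cdot A=0$ in $N_1$ and $\ch_2(E)\cdot A=0$.
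\begin{enumerate}
\item If $E$ is not $A\eta$-semistable, there is a class
$$
y=\sum_ja_jc_1(F_j)+a\,c_1(E),\qquad F_j\subset E,\quad a_j>0,
$$
with $q_A(y)\ge0$ and $q_A(y,\eta)>0$.
\item If $E$ is $A\eta$-semistable and $F\subset E$ is saturated of degree zero, then $c_1(F)$ lies in the radical of $q_A$.
\end{enumerate}
\end{cor}

\begin{proof}
Normalize $q_A(\eta)=1$, and write $|z|^2=-q_A(z)$ on $\eta^\perp$. Take the Harder-Narasimhan filtration $(F_j)$ in case (1), and $0\subset F\subset E$ in case (2). For the quotients, write $x_i=c_1(Q_i)/r_i=\mu_i\eta+x_i'$ with $x_i'\in\eta^\perp$. Proposition \ref{prop:bog} and $\ch_2(E)A=0$ give $\sum r_iq_A(x_i)\ge0$, that is,
$$
\sum r_i|x_i'|^2\le\sigma:=\sum r_i\mu_i^2.
$$
In case (2), $\sigma=0$, and (H1) applies. In case (1), $\sigma>0$. Put $y=\sum r_i\mu_ix_i$, which has the stated form by summation by parts. Then $y=\sigma\eta+y'$ with $y'\in\eta^\perp$, and $|y'|\le\sigma$ by the Cauchy-Schwarz inequality.
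\end{proof}

\section{The neutral class}

The eigenvalues of $f^*$ have modulus in $[d_2^{-1},d_1]$ on $N$, and in $[d_1^{-1},d_2]$ on $N_1$. By the Perron-Frobenius theorem, $d_1$ and $d_2^{-1}$ have nef eigenvectors. Note also that $q_H$ has no isotropic plane.

\begin{lem}\label{lem:equal}
If $d_1$ is a Salem number, then $d_1=d_2$.
\end{lem}

\begin{proof}
The conjugate $d_1^{-1}$ has a real eigenvector $L\in N$. Let $M$ be an eigenvector for $d_2^{-1}\le d_1^{-1}$. The products $L^2,LM,M^2$ would have eigenvalues smaller than $d_1^{-1}$, so they vanish. Thus $L$ and $M$ are proportional.
\end{proof}

From now on $d_1=d_2=\lambda>1$. The same argument shows that $L_\pm^2=0$, that the eigenspaces for $\lambda^{\pm1}$ are lines, and that $\zeta\ne0$. Thus $D=L_++L_-$ is nef, with $D^2=2\zeta$ and $D^3=0$. Every big class has positive degree on $\zeta$.

Write $N=N^h\oplus N^0$, where $N^0$ is the sum of the generalized eigenspaces for eigenvalues of modulus one, and $N^h$ is the sum of the others. Comparing growth rates, we see that $N^h$ annihilates $N^0\cdot N^0$ and every periodic curve class. Put
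$$
R=\{\nu\in N:\ \nu\cdot L_+=\nu\cdot L_-=0\text{ in }N_1\}\subset\zeta^\perp.
$$
Since $R$ is $q_H$-orthogonal to $D$, the form $q_H$ is negative definite on $R$.

\begin{lem}\label{lem:neutral}
$N^0\cap\zeta^\perp\subset R$.
\end{lem}

\begin{proof}
A class $\nu\in N^0\cap\zeta^\perp$ is isotropic for $q_{L_+}$ and orthogonal to the isotropic class $L_-$. By (H1) and (H2), $L_+\nu=c\,\zeta$ for some $c\in\R$. Then $\lambda^kL_+\cdot f^{k*}\nu=c\,\zeta$ for all $k$, and $k\to-\infty$ gives $c=0$. The argument for $L_-$ is symmetric.
\end{proof}

\begin{defi}
A curve $C$ is \emph{$D$-trivial} if $D\cdot C=0$. A prime divisor $Z$ is \emph{null} if $D\cdot Z\cdot H=0$.
\end{defi}

By the Hodge index theorem on a resolution of $Z$, a nef class $x$ with $x\cdot Z\cdot H=0$ is numerically trivial on $Z$. In particular, null divisors lie in $R$. They are linearly independent. Indeed, a relation would equate two effective combinations without common components, and their common class would have $q_H\ge0$, hence be zero. So there are finitely many null divisors $Z_i$, and $f$ permutes them. Let $W$ be their union and $\Wcal\subset R$ their span. Define
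$$
R_0=\{\nu\in R:\ q_H(\nu,\Wcal)=0\},\qquad
B=\{b\in N:\ b\cdot C=0\text{ for all curves }C\subset W\}.
$$
The subspaces $B$ and $\Wcal$ are rational and invariant, $B\cdot\Wcal=0$, and $B\cap\Wcal=0$. Since $R=R_0\oplus\Wcal$, Lemma \ref{lem:neutral} gives
\begin{equation}\label{eqn:perp}
\zeta^\perp=N^h+R_0+\Wcal.
\end{equation}

\begin{lem}\label{lem:siu}
\begin{enumerate}
\item The class of a covering family of $D$-trivial curves is periodic.
\item The restriction of $f$ to $W$ has zero entropy, and $N^h\subset B$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $m\in\Z$. Since $D^2\cdot f^{m*}H=D^2\cdot H$, we have
$$
(tD+2H)^3-3(tD+2H)^2\cdot f^{m*}H=3t^2D^2H+O(t).
$$
So $\beta=tD+2H-f^{m*}H$ is big for large $t$, by Siu's inequality \cite[Thm.\ 2.2.15]{Laz}.

For a class $c$ as in (1), it follows that $f^{m*}H\cdot c\le2H\cdot c$ for every $m$. The orbit of $c$ is therefore a bounded set of integral classes, hence finite.

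For (2), pass to an iterate fixing a null divisor $Z$, and lift $f$ to the minimal resolution $\widetilde Z$. If the entropy there is positive, there is a nonzero nef class $\ell$ on $\widetilde Z$ with $f^*\ell=\vartheta^{-1}\ell$, $\vartheta>1$. Invariance gives $Z\cdot\ell=0$. Write $\beta\equiv aZ+Z'$, with $Z'$ effective and not containing $Z$. Then
$$
0\le\beta\cdot\ell=(2-\vartheta^m)\,H\cdot\ell,
$$
which is false for large $m$. So the entropy is zero. All eigenvalues of $f^*$ on $N^1(\widetilde Z)$ then have modulus one, and $N^h$ restricts to zero.
\end{proof}

\section{The nefness theorem}

The classes used to refactor $\zeta$ are supplied by the following result.

\begin{thm}\label{thm:nef}
Every class in $\R L_++\R L_-+R_0$ that is sufficiently close to $D$ is nef. Moreover, $\nu^3=0$ for all $\nu\in R_0$.
\end{thm}

We begin with an estimate for volumes.

\begin{lem}\label{lem:vol}
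Let $p:X'\to X$ be a birational morphism from a smooth projective threefold. Let $S\in|H|$ be such that $S'=p^*S$ is smooth. Suppose that $M\in N^1(X')_\R$ is $p$-ample and $M|_{S'}$ is ample. Then for $s\ge0$,
$$
0\le\vol(M+sp^*H)-(M+sp^*H)^3\le\vol(M)-M^3.
$$
\end{lem}

\begin{proof}
By continuity and homogeneity, assume $M$ and $s$ are integral. Put $M_j=K_{X'}+mM+jS'$, for $m\geq1$ and $j\ge0$, and consider
$$
0\to\Ocal(M_j)\to\Ocal(M_{j+1})\to\Ocal_{S'}(K_{S'}+mM+jS')\to0.
$$
By Kodaira vanishing on $S'$, the number $h^1(M_j)$ is nonincreasing in $j$, and $h^i(M_j)$ is independent of $j$ for $i\ge2$. The latter is zero for large $j$, by relative Kodaira vanishing and Serre vanishing. Hence
$$
0\le h^0(M_j)-\chi(M_j)\le h^0(M_0)-\chi(M_0).
$$
Take $j=ms$, divide by $m^3/6$, and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nef}]
Let $S\in|H|$ be very general. We claim that each $D$-trivial irreducible curve on $S$ has the form $Z\cap S$ with $Z$ null. Such a curve moves in one of countably many irreducible families of $D$-trivial curves, and a general member of $|H|$ contains a curve of that family. A curve imposes at least three conditions on $|H|$, so the family has dimension at least three.

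If the family covered $X$, a one-parameter subfamily would pass through a general point. The class $D$ has degree zero on its members and on the multisection contracted to that point. By the Hodge index theorem, $D$ would be numerically trivial on the surface swept out. This would give infinitely many null divisors. So the family sweeps out a surface $Z$. By Bertini's theorem $Z\cap S$ is irreducible, so it equals our curve, and $Z$ is null. This proves the claim.

The class $D|_S$ is nef and big, so it is the sum of an ample class and an effective divisor. Let $x=aL_++bL_-+\nu$, with $\nu\in R_0$, be close to $D$. Only components of that effective divisor can have negative degree on $x$. Those with positive $D$-degree keep positive degree, and the others have degree zero by the claim. Thus $x|_S$ is nef.

Since $x\cdot\zeta=0$, we have $\vol(x)=0$. Apply Lemma \ref{lem:vol} to $x+s'H$ and let $s'\to0$. This gives
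$$
0\le\vol(x+sH)-(x+sH)^3\le-x^3=-\nu^3\qquad(s\ge0).
$$
The same holds for $-\nu$. Therefore $\nu^3=0$ and
\begin{equation}\label{eqn:voleq}
\vol(x+sH)=(x+sH)^3\qquad(s\ge0).
\end{equation}

Suppose $x\cdot C<0$ for an irreducible curve $C$. Choose $s>0$ such that $M=x+sH$ still has $M\cdot C<0$. Ampleness of $M|_S$ is an open condition on $S$, so we may move $S$ to meet $C$ transversally at smooth points. Let $p:X'\to X$ resolve $C$ by point blow-ups and then blow up its strict transform. Choose an effective exceptional divisor $E$ with $-E$ relatively ample, and let $e>0$ be its coefficient along the divisor dominating $C$. For small $c>0$, Lemma \ref{lem:vol} applies to $p^*M-cE$. So
$$
\vol(M)\ge\vol(p^*M-cE)\ge(p^*M-cE)^3=M^3-3c^2e^2\,M\cdot C+O(c^3)>M^3,
$$
contradicting \eqref{eqn:voleq}.
\end{proof}

\begin{cor}\label{cor:R}
\begin{enumerate}
\item $R_0$ annihilates every $D$-trivial curve. In particular, $R_0\subset B$.
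\item If $0\neq\nu\in R_0\cap N^0$, then $\nu^2$ is a negative multiple of $\zeta$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), use that $D\pm s\nu$ are both nef for small $s$. For (2), $\nu^2$ annihilates $N^h$. It annihilates $R_0$ because the cubic form vanishes there, and $\Wcal$ because $\nu\in B$. By \eqref{eqn:perp} it is a multiple of $\zeta$, and $\nu^2H<0$.
\end{proof}

\section{Kummer rigidity}

This section is devoted to item (1) of the introduction.

\begin{thm}\label{thm:kummer}
Let $f$ be an automorphism of a smooth projective threefold with $d_1=d_2>1$. If $\zeta$ is not rational, then $f$ is primitive and Kummer.
\end{thm}

\begin{rmk}
This case does occur. Let $\tau=4+\sqrt{-1}$. The polynomial $t^3-\tau t^2+\bar\tau t-1$ is irreducible over $\Q(\sqrt{-1})$, and its roots are $a,b,1/\bar a$ with $|a|>1=|b|$. Its companion matrix acts on $(\C/\Z[\sqrt{-1}])^3$ with $d_1=d_2=|a|^2$. The neutral class is carried by the $b$-eigenline, which is not tangent to a subtorus.
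\end{rmk}

Assume for the rest of the section that $\zeta$ is not rational. Put $P=N^h+R_0$. We have shown that $P\subset B$ and $\zeta^\perp=P\oplus\Wcal$. As $\zeta^\perp$ is not a rational subspace, neither is $P$. Consequently $P=B\cap\zeta^\perp$ is an irrational hyperplane in $B$, and
$$
N=B\oplus\Wcal.
$$
Write $H=\xi-Z_+$ accordingly. The matrix $q_H(Z_i,Z_j)$ is negative definite with nonnegative entries off the diagonal, and $q_H(Z_+,Z_i)=-H^2Z_i<0$. So every $Z_i$ has positive coefficient in $Z_+$. Hence $\xi=H+Z_+$ is rational and big, and it is nef because it is trivial on $W$. On $B$ we have $q_\xi=q_H$, and $B$ is the $q_H$-orthogonal complement of $\Wcal$. It follows that the radical of $q_\xi$ is $\Wcal$.

\begin{lem}\label{lem:rational}
\begin{enumerate}
\item A periodic rational curve class that annihilates $R_0$ annihilates $B$.
\item A periodic rational class $c\in N$ with $c^2\cdot R_0=0$ lies in $\Wcal$.
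\item $X$ is not covered by $D$-trivial curves, and $f$ is primitive.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The class defines a rational linear form on $B$ that vanishes on the irrational hyperplane $P$.

(2) Write $c=b+w$ in $B\oplus\Wcal$. Then $b$ is periodic and rational. By (1), $b^2\cdot B=c^2\cdot B=0$, so $b^2=0$ in $N_1$. If $b\cdot\zeta=0$, then $b\in R$ by Lemma \ref{lem:neutral}, and hence $b=0$.

Suppose $b\cdot\zeta\ne0$. Let $B^c\subset B$ be the sum of the generalized eigenspaces for roots of unity. Write $x\in B^c$ as $t(x)b+\nu$, where $t(x)=(x\cdot\zeta)/(b\cdot\zeta)$. Then $\nu\in R_0\cap N^0$, so $\nu^3=0$ and
$$
x^3=3\,t(x)\,(b\cdot x^2).
$$
By Corollary \ref{cor:R}(2), the rational quadratic form $b\cdot x^2=b\cdot\nu^2$ is nonzero unless $B^c=\R b$. In either case $t$ is a rational linear form on $B^c$. Now $\zeta$ vanishes on $\Wcal$ and on the rational invariant complement of $B^c$ in $B$. So $\zeta$ is rational, a contradiction.

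(3) By Lemma \ref{lem:siu}(1), Corollary \ref{cor:R}(1) and part (1), a covering family of $D$-trivial curves would have degree zero on the big class $\xi$. This is impossible. It also excludes an invariant fibration over a surface, whose general fibres have invariant class and so are $D$-trivial.

For an invariant fibration over a curve, which we may take to have connected fibres, let $F$ be the closure of a general fibre. Then $F^2$ is effective and invariant, so its components are $D$-trivial. Thus $F^2\cdot R_0=0$, and $F\in\Wcal$ by (2). This makes every general fibre null, which is again impossible.
\end{proof}

\begin{prop}\label{prop:chern}
We have $K_X\in\Wcal$ and $c_2(X)\cdot B=0$. The bundle $T_X$ is semistable with respect to $\xi H$.
\end{prop}

\begin{proof}
Suppose $K_X\cdot\zeta<0$. Apply bend and break \cite[Thm.\ II.5.8]{Ko} to complete intersection curves for a rational ample class within $O(\varepsilon)$ of $D$. Since $D^3=0$, we obtain rational curves $C$ through general points with $(D+\varepsilon H)\cdot C=O(\varepsilon)$. Their $H$-degrees are bounded, so finitely many classes occur, and $D\cdot C=0$ for small $\varepsilon$. This contradicts Lemma \ref{lem:rational}(3). Thus $K_X\cdot\zeta\ge0$.

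Next, let $E$ be a $\zeta$-semistable torsion-free Higgs sheaf whose Chern classes are invariant. For $\nu\in R_0$ and small $s$, apply Proposition \ref{prop:bog} with $A=D\pm s\nu$ and $\eta=D$. Since $A\eta=2\zeta$ and $\Delta(E)\cdot D=0$, we get
\begin{equation}\label{eqn:vanish}
\Delta(E)\cdot R_0=0.
\end{equation}

Let $G\subset\Omega^1_X$ be the first step of the Harder-Narasimhan filtration for $\zeta$. It is invariant. Let $r$ be its rank and $\mu$ its slope, and suppose $\mu>0$. Give $G\oplus\Ocal_X$ the Higgs field defined by the inclusion $G\to\Ocal_X\otimes\Omega^1_X$. A Higgs subsheaf whose projection to $G$ has rank $r'>0$ meets $\Ocal_X$ nontrivially, so its slope is at most $r'\mu/(r'+1)$. Hence $G\oplus\Ocal_X$ is semistable. Applying \eqref{eqn:vanish} to it and to $G$ gives $c_1(G)^2\cdot R_0=0$. By Lemma \ref{lem:rational}(2), $c_1(G)\in\Wcal$, contrary to $\mu>0$.

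So $K_X\cdot\zeta=0$ and $T_X$ is $\zeta$-semistable. Then $K_X\in R=R_0\oplus\Wcal$, which implies $K_X^2\cdot R_0=0$. Therefore $K_X\in\Wcal$. Now \eqref{eqn:vanish} for $T_X$ and Lemma \ref{lem:rational}(1) give $c_2(X)\cdot B=0$.

It remains to change the polarization. Suppose $T_X$ is not $L_+\xi$-semistable. Take $y$ from Corollary \ref{cor:walls}, with $A=L_+$ and $\eta=\xi$. By $\zeta$-semistability, $q_{L_+}(y,L_-)\le0$. So (H2) gives $L_+y=c\,\zeta$ with $c>0$. For every $k$, we then have
$$
c\,\zeta\cdot H=y\cdot L_+\cdot f^{k*}H=\lambda^{-k}(f^{-k*}y)\cdot L_+\cdot H\le C\lambda^{-k}.
$$
The last step uses \eqref{eqn:bound}, since $f$ takes subsheaves of $T_X$ to subsheaves of $T_X$. This is absurd for large $k$. Thus $T_X$ is semistable of degree zero for $L_+\xi$, likewise for $L_-\xi$, and hence for $D\xi$.

Finally, suppose $T_X$ is not $\xi H$-semistable, and take $y$ for $A=\xi$ and $\eta=H$. Then $q_\xi(y,D)\le0$, whereas $q_\xi(D)>0$. This contradicts (H2).
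\end{proof}

The class $-Z_+$ is ample on $W$. By Grauert's criterion \cite{Gr}, there is a contraction $X\to Y$ of the connected components of $W$ to points, with $Y$ a normal compact complex space. Put $U=X\setminus W$. As $U$ is the complement of a finite set in $Y$, meromorphic functions on $U$ extend, and plurisubharmonic functions on $U$ are constant. In particular, every holomorphic subbundle of $T_X|_U$, and the kernel of every map from $T_X|_U$ to a vector bundle, extends to a saturated subsheaf of $T_X$.

\begin{prop}\label{prop:notstable}
$T_X$ is not stable with respect to $\xi H$.
\end{prop}

\begin{proof}
Assume it is stable. We construct a flat metric on $T_X|_U$.

Fix a K\"ahler form $\omega\in c_1(H)$. Choose a metric on $Z_+$ whose curvature $\alpha$ is negative near the closure of a neighborhood $\Ncal$ of $W$. Let $\psi$ be the logarithm of the norm of the canonical section, so that $dd^c\psi=[Z_+]-\alpha$. The class $\xi+\varepsilon H$ contains a K\"ahler form $(1+\varepsilon)\omega+\alpha+dd^c\varphi_\varepsilon$. Replace $\varphi_\varepsilon$ by a regularized maximum of $\varphi_\varepsilon-C_\varepsilon$ and $\psi$, with $C_\varepsilon$ large. This gives K\"ahler forms $\theta_\varepsilon\in\xi+\varepsilon H$ that equal $(1+\varepsilon)\omega$ on compact sets exhausting $U$.

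Degrees with respect to $\xi H$ are discrete. By \eqref{eqn:bound}, $T_X$ is therefore stable for $[\omega][\theta_\varepsilon]$ when $\varepsilon$ is small. Let $h_\varepsilon$ be the metric of Theorem \ref{thm:cw} for the pair $(\omega,\theta_\varepsilon)$. By Proposition \ref{prop:chern},
$$
\kappa_\varepsilon\to0,\qquad\int_X\tr(F'_\varepsilon\wedge F'_\varepsilon)\wedge\theta_\varepsilon\to0.
$$
The integrand is nonpositive. On the exhausting sets, it is a constant multiple of $|F_\varepsilon'|^2\omega^3$, and $h_\varepsilon$ is Hermitian-Einstein for $\omega$. So the curvature tends to zero in $L^2_{loc}(U)$. By $\varepsilon$-regularity and Uhlenbeck compactness (see \cite[Thm.\ 1.1]{CW2}), a subsequence of the connections converges smoothly on compact sets, modulo gauge, to a flat unitary bundle $E_\infty\to U$.

Fix a smooth metric $h_0$ on $T_X$. Let $\Phi_\varepsilon$ be the identity map from $(T_X,h_0)$ to $(T_X,h_\varepsilon)$, and put $u_\varepsilon=\log|\Phi_\varepsilon|$. Rescale $h_\varepsilon$ so that $\sup_{X\setminus\Ncal}u_\varepsilon=0$. The Hermitian-Einstein equation gives
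$$
dd^cu_\varepsilon\wedge\omega\wedge\theta_\varepsilon\ge-C\omega^2\wedge\theta_\varepsilon,
$$
with $C$ independent of $\varepsilon$. So for a fixed large $a$, the function $u_\varepsilon+a\psi$ has no local maximum in $\Ncal\setminus W$. It tends to $-\infty$ along $W$, and therefore $u_\varepsilon\le-a\psi+C'$ on $U$. A subsequence of $\Phi_\varepsilon$ converges to a nonzero holomorphic map $\Phi:T_X|_U\to E_\infty$ with the same bound.

Let $k$ be the generic rank of $\Phi$. Extend its kernel to a saturated subsheaf $F\subset T_X$, and put $\mathcal L=\det(T_X/F)$. The map $\Lambda^k\Phi$ induces a nonzero map $\mathcal L|_U\to\Lambda^kE_\infty$. The logarithm of its norm is a plurisubharmonic weight for $\mathcal L^{-1}$ on $U$. By the bound on $\Phi$, it defines a closed positive current in the class $kaZ_+-c_1(\mathcal L)$ on $X$. Since $Z_+\xi=0$, we get $\deg\mathcal L\le0$, and stability forces $k=3$.

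The current now has degree zero on $\xi H$. Every divisor not contained in $W$ has positive degree, so $\det\Phi$ has no zeros in $U$. Thus $\Phi$ is an isomorphism, and $T_X|_U$ has a flat Hermitian metric $h$.

The metric $f^*h$ is also flat. The squared norm of the identity map between $h$ and $f^*h$ is plurisubharmonic, hence constant, so this map is parallel. The eigenbundles of $h^{-1}f^*h$ extend to subsheaves of $T_X$ whose degrees add up to zero. By stability, $f^*h=c\,h$ for a constant $c$.

By recurrence, all Lyapunov exponents of an ergodic invariant measure on $U$ are equal to $\frac12\log c$. Ruelle's inequality, for $f$ or for $f^{-1}$, shows that such a measure has zero entropy. The same holds on $W$ by Lemma \ref{lem:siu}(2). This contradicts the Gromov-Yomdin theorem, by which $f$ has entropy $\log\lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kummer}]
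Primitivity was shown in Lemma \ref{lem:rational}. Suppose first that the irregularity $h^1(\Ocal_X)$ is positive. By primitivity the Albanese map is generically finite onto its image, so the Kodaira dimension is nonnegative. The Iitaka fibration is invariant and $f$ has infinite order, so the Kodaira dimension is zero. By Kawamata's theorem \cite{Ka}, the Albanese map is birational, and we are done.

Now let $h^1(\Ocal_X)=0$. By Propositions \ref{prop:chern} and \ref{prop:notstable} and Corollary \ref{cor:walls}(2), $T_X$ has a saturated subsheaf of rank one or two with first Chern class in $\Wcal$. So there is a line bundle $\mathcal L$ with $c_1(\mathcal L)\in\Wcal$ that maps nontrivially to $T_X$ or to $\Omega^1_X$. Its restriction to $U$ is torsion.

The group $\Gamma=H_1(U,\Z)$ is finite, because the $Z_i$ are linearly independent. Let $U_1\to U$ be the associated cover. It trivializes $\mathcal L$, and $f$ lifts to $U_1$ and normalizes $\Gamma$. Extend it to normal finite covers $X_1\to X$ and $Y_1\to Y$, and let $\widehat X$ be a functorial resolution of $X_1$. The lift $\widehat f$ has the same dynamical degrees \cite{DN}. Its neutral class is the pullback of $\zeta$, which is not rational. It suffices to show that $h^1(\Ocal_{\widehat X})>0$. For then $\widehat X$ is birational to its Albanese variety $\mathsf A$, and $X$ is equivariantly birational to $\mathsf A/\Gamma$.

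If $\mathcal L$ maps to $\Omega_X^1$, we get a nonzero holomorphic $1$-form on $U_1$. The threefold $Y_1$ has isolated singularities, so the form extends to any resolution \cite{vSS,Fl}, as required.

Otherwise $Y_1$ has a nonzero vector field. Suppose $h^1(\Ocal_{\widehat X})=0$. By \cite{Fu}, applied to a functorial resolution of $Y_1$, the group $\Aut^0(Y_1)$ is linear algebraic and acts meromorphically. Choose an eigenvector of $\widehat f$ in its Lie algebra. The Zariski closure of the corresponding one-parameter subgroup is a connected commutative group normalized by $\widehat f$. Since $\widehat f$ is primitive, this group has a dense orbit $O$, which is affine and $\widehat f$-invariant.

The coordinate functions of $O$ are regular on an invariant open subset of $\widehat X$. So the divisorial part of the complement of that subset is a big invariant divisor $\beta$. For an ample class $\widehat H$, the numbers $\beta\cdot(\widehat f^{k*}\widehat H)^2$ are independent of $k$. They dominate a fixed positive multiple of $\widehat H\cdot(\widehat f^{k*}\widehat H)^2$, which is unbounded. This contradiction completes the proof.
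\end{proof}

\section{Invariant fibrations}\label{sec:fib}

We turn to item (2).

\begin{thm}\label{thm:salem}
Let $f$ be an automorphism of a smooth projective threefold such that $d_1$ is a Salem number. Then $d_1=d_2$ and $\zeta$ is rational. If $K_X\cdot\zeta\le0$, then $f$ is imprimitive.
\end{thm}

In the case $K_X\cdot\zeta=0=\chi(\Ocal_X)$, we use the following special case of the main theorem of \cite{OAI}.

\begin{thm}[\cite{OAI}]\label{thm:oai}
On a projective manifold with $K_X\equiv0$, every nef line bundle is numerically equivalent to a semiample $\Q$-line bundle.
\end{thm}

The equality $d_1=d_2$ is Lemma \ref{lem:equal}. Choose $L_+$ defined over $\Q(\lambda)$, and let $V\subset N$ be the rational subspace whose complexification is spanned by the Galois conjugates of $L_+$. It contains $L_-$. The remaining conjugates have eigenvalues of modulus one and different from $1$. They annihilate $\zeta$, and like $L_+$ they annihilate every null divisor. By Lemma \ref{lem:neutral},
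$$
V\subset\R L_++\R L_-+(R_0\cap N^0).
$$
Theorem \ref{thm:nef} and Corollary \ref{cor:R} now give
\begin{equation}\label{eqn:V}
V^3=0,\qquad V\cdot V=\R\zeta,\qquad D\text{ has a nef neighborhood in }V.
\end{equation}
In particular, $\zeta$ is rational. No eigenvalue on $V$ is a root of unity. So $V$ contains no nonzero periodic class, and it annihilates $K_X^2$ and $c_2(X)$. Fix an integral class $x$ in the interior of the nef cone of $V$. Then $x^2$ is a positive multiple of $\zeta$.

\begin{lem}\label{lem:vertical}
If some prime divisor $Z$ with $Z\cdot\zeta=0$ is not periodic, then $f$ is imprimitive. This happens if $x$ is numerically equivalent to an effective $\Q$-divisor.
\end{lem}

\begin{proof}
The action of $f^*$ on $\Pic(X)$ satisfies a monic integral polynomial. So there is a linear equivalence among the distinct prime divisors $f^{k*}Z$. Consider the field generated by all rational functions whose zeros and poles have $\zeta$-degree zero. It is invariant and, by the relation just found, larger than $\C$. Its transcendence degree is less than three, since otherwise a sum of polar divisors would be big of $\zeta$-degree zero. It therefore defines an invariant fibration.

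For the last statement, all components of the effective divisor have $\zeta$-degree zero. They cannot all be periodic, because $x$ is not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:salem}]
If $K_X\cdot\zeta<0$, then
$$
\chi(mx)=-\tfrac14m^2K_X\cdot x^2+\chi(\Ocal_X)
$$
grows quadratically, while $h^2(mx)=O(m)$ by \cite[Thm.\ 1.4.40]{Laz}. So a multiple of $x$ is effective, and Lemma \ref{lem:vertical} applies.

Assume now that $K_X\cdot\zeta=0$ and that $f$ is primitive. Then $T_X$ is $\zeta$-semistable. Otherwise its maximal destabilizing subsheaf would be a proper invariant subsheaf of positive slope, and by \cite[Thms.\ 1.1 and 1.4]{CP} it would be a foliation with algebraic leaves. Since $\Omega^2_X=T_X\otimes K_X$, every $\Omega_X^p$ is $\zeta$-semistable of degree zero.

\emph{Case 1: $\chi(\Ocal_X)\ne0$.}
By Dirichlet's theorem, there are line bundles $M_j$ with classes in $V$ and numbers $t_j\to\infty$ such that $M_j-t_jD\to0$. We claim that for large $j$, the bundle $M_j$ has a singular metric with positive curvature current and trivial multiplier ideal.

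For a pseudoeffective class $z$, let $\mathrm{lel}(z)$ be the supremum of the Lelong numbers of all closed positive currents in $z$. This function is homogeneous, $f$-invariant, and bounded by $Cz\cdot H^2$. So $\mathrm{lel}(L_\pm)=0$. Write
$$
M_j=(t_j-\delta)D+(\delta D+M_j-t_jD).
$$
For fixed $\delta>0$ and large $j$, the last term is nef by \eqref{eqn:V}, and it has size $O(\delta)$. Adding positive currents in this class and in the multiples of $L_\pm$, we get one with Lelong numbers $O(\delta)$. For small $\delta$, Skoda's integrability theorem proves the claim.

By Riemann-Roch, $\chi(K_X+M_j)=-\chi(\Ocal_X)\ne0$. For a metric with trivial multiplier ideal, the hard Lefschetz theorem \cite[Thm.\ 0.1]{DPS} gives surjections
$$
H^0(X,\Omega_X^p\otimes M_j)\to H^{3-p}(X,K_X\otimes M_j).
$$
After passing to a subsequence, there are nonzero maps $s_j:M_j^{-1}\to\Omega^p_X$ for one fixed $p$. Let $G$ be the saturation of the subsheaf they generate, and let $r$ be its rank. We can choose $r-1$ of the maps whose wedge product with $s_j$ is nonzero for infinitely many $j$. This gives effective divisors
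$$
E_j\equiv c_1(G)+M+M_j,
$$
with $M\in V$ fixed. Since $c_1(G)\cdot\zeta\le0$, all their components have $\zeta$-degree zero. The differences $E_j-E_{j'}$ include nonzero classes in $V$, so some component is not periodic. Lemma \ref{lem:vertical} gives a contradiction.

\emph{Case 2: $\chi(\Ocal_X)=0$.}
Here $X$ is not rationally connected. The maximal rationally connected fibration is invariant, so $X$ is not uniruled. By the minimal model program and abundance for threefolds, and by invariance of the Iitaka fibration, $X$ has Kodaira dimension zero. If $h^1(\Ocal_X)>0$, then primitivity and \cite{Ka} allow us to replace $X$ by its Albanese variety. There every nef class is numerically semiample, and Lemma \ref{lem:vertical} applies. So assume $h^1(\Ocal_X)=0$.

The components of an effective pluricanonical divisor are periodic and have $\zeta$-degree zero. By Lemma \ref{lem:neutral} they are null, so $x$ is trivial on them. Every curve contracted by a step of the minimal model program lies in the transform of this divisor. Hence $x$ descends at each step, and a multiple of it comes from a nef line bundle $M$ on a $\Q$-factorial terminal minimal model $X_0$.

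From $\chi(\Ocal_{X_0})=0=h^1(\Ocal_{X_0})$ we get $h^3(\Ocal_{X_0})>0$. Therefore $K_{X_0}\sim0$ and $h^2(\Ocal_{X_0})=0$. By \cite[Thm.\ 1.3]{NS}, $X_0$ has a smoothing $X_t$ over a disc. Both $M$ and an ample bundle extend to the family, and $M_t$ is nef for very general $t$. Theorem \ref{thm:oai} and $h^1(\Ocal_{X_t})=0$ show that a multiple of $M_t$ has a section. One multiple works for uncountably many $t$, and so also for $t=0$, by semicontinuity. Thus $x$ is numerically effective in the sense of Lemma \ref{lem:vertical}, a contradiction.
\end{proof}

\section{Calabi-Yau threefolds}

When the canonical class is trivial, the Salem condition describes the imprimitive automorphisms completely, and the fibration can be taken to be holomorphic.

\begin{cor}\label{cor:cy}
Let $X$ be a smooth projective threefold with $K_X\equiv0$, and let $f$ be an automorphism of positive entropy. The following are equivalent:
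\begin{enumerate}
\item $f$ is imprimitive;
\item $d_1(f)$ is a Salem number;
\item there is an elliptic fibration $X\to S$ onto a normal projective surface such that $f$ descends to an automorphism of $S$.
\end{enumerate}
\end{cor}

\begin{proof}
That (1) implies (2) is the theorem of Oguiso and Truong \cite{OT} quoted in the introduction, and (3) clearly implies (1). Assume (2). By Theorem \ref{thm:oai}, the class $x$ of Section \ref{sec:fib} is numerically semiample. Since $x^2\ne0=x^3$, it defines a morphism with connected fibres onto a normal surface $S$. The general fibre has genus one by adjunction. Because $x$ lies in the interior of the nef cone of $V$, the contracted curves are exactly those annihilated by $V$. This set of curves is invariant, so $f$ descends to $S$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCK} E. Bedford, S. Cantat and K. Kim, \emph{Pseudo-automorphisms with no invariant foliation}, J. Mod. Dyn. 8 (2014).

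\bibitem{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem{CZ} S. Cantat and A. Zeghib, \emph{Holomorphic actions, Kummer examples, and Zimmer program}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{CW} X. Chen and R. A. Wentworth, \emph{The nonabelian Hodge correspondence for balanced Hermitian metrics of Hodge-Riemann type}, arXiv preprint, 2021.

\bibitem{CW2} X. Chen and R. A. Wentworth, \emph{Compactness for $\Omega$-Yang-Mills connections}, arXiv:2106.09131.

\bibitem{dFKL} T. de Fernex, A. K\"uronya and R. Lazarsfeld, \emph{Higher cohomology of divisors on a projective variety}, Math. Ann. 337 (2007).

\bibitem{DPS} J.-P. Demailly, T. Peternell and M. Schneider, \emph{Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat. J. Math. 12 (2001).

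\bibitem{DN} T.-C. Dinh and V.-A. Nguy\^en, \emph{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).

\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J. 123 (2004).

\bibitem{Fl} H. Flenner, \emph{Extendability of differential forms on non-isolated singularities}, Invent. Math. 94 (1988).

\bibitem{Fu} A. Fujiki, \emph{On automorphism groups of compact K\"ahler manifolds}, Invent. Math. 44 (1978).

\bibitem{Gr} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962).

\bibitem{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem{Gu} V. Guedj, \emph{Propri\'et\'es ergodiques des applications rationnelles}, Panor. Synth\`eses 30 (2010).

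\bibitem{Ka} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Ku} A. K\"uronya, \emph{Positivity on subvarieties and vanishing of higher cohomology}, Ann. Inst. Fourier 63 (2013).

\bibitem{La} A. Langer, \emph{Bogomolov's inequality for Higgs sheaves in positive characteristic}, Invent. Math. 199 (2015).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LOP} V. Lazi\'c, K. Oguiso and T. Peternell, \emph{Nef line bundles on Calabi-Yau threefolds, I}, Int. Math. Res. Not. (2020).

\bibitem{Le} J. Lesieutre, \emph{Some constraints on positive entropy automorphisms of smooth threefolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{LB} F. Lo Bianco, \emph{On the cohomological action of automorphisms of compact K\"ahler threefolds}, arXiv:1712.08453.

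\bibitem{NS} Y. Namikawa and J. H. M. Steenbrink, \emph{Global smoothing of Calabi-Yau threefolds}, Invent. Math. 122 (1995).

\bibitem{Og} K. Oguiso, \emph{Some aspects of explicit birational geometry inspired by complex dynamics}, Proc. ICM 2014, arXiv:1404.2982.

\bibitem{OT} K. Oguiso and T. T. Truong, \emph{Salem numbers in dynamics on K\"ahler threefolds and complex tori}, Math. Z. 278 (2014).

\bibitem{OAI} OpenAI, \emph{Numerical semiampleness of nef adjoint classes on compact K\"ahler manifolds}, preprint, October 2026, github.com/openai/math.

\bibitem{Si} C. T. Simpson, \emph{Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).

\bibitem{vSS} D. van Straten and J. Steenbrink, \emph{Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg 55 (1985).

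\bibitem{Zh} D.-Q. Zhang, \emph{Compact K\"ahler manifolds with automorphism groups of maximal rank}, arXiv:1307.0196.

\end{thebibliography}

\end{document}
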